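\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\lf}{left}\DeclareMathOperator{\rt}{right}\DeclareMathOperator{\tw}{tw}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\m}{\mathfrak m}
\newcommand{\un}{\mathfrak u}\newcommand{\z}{\mathfrak z}\newcommand{\tor}{\mathfrak t}
\newcommand{\X}{\mathcal X}\newcommand{\U}{\mathcal U}\newcommand{\V}{\mathcal V}
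\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Wiegold's conjecture in large characteristic]{Wiegold's conjecture for the groups of Lie type in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n\ge3$, any two generating $n$-tuples of a finite simple group of Lie type are Nielsen equivalent, provided the characteristic is large with respect to the rank. The main step is a proof of Gelander's conjecture: for $n\ge 3$, a Zariski dense $n$-tuple in a complex simple algebraic group is Nielsen equivalent to one whose first two entries are already Zariski dense.
\end{abstract}
\maketitle

\section{Introduction}

Two $n$-tuples in a group are Nielsen equivalent if one can be transformed into the other by permuting entries, inverting an entry and multiplying an entry by another one. Equivalently, they lie in the same orbit of $\Aut(F)$, where $F$ is the free group of rank $n$. Wiegold conjectured that, for $n\ge3$, the generating $n$-tuples of a finite simple group form a single class (see \cite{Lu}). We prove this for the groups of Lie type whose characteristic is large compared with the rank. The value $n=2$ has to be excluded, since the order of the commutator is then an invariant.

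Much work has gone into finding explicit generating pairs of these groups. For instance Pellegrini, Tamburini Bellani and Vsemirnov \cite{PTV} obtained uniform pairs for the $4$-dimensional classical groups, starting from the equality case of Scott's formula \cite{Sc}. Our result turns any such pair into a normal form for all longer generating tuples. The proof also rests on the equality case of a dimension count in cohomology, applied here to a variety $X$ of complex representations of $F$ which is invariant under a subgroup of finite index of $\Aut(F)$.

Sections \ref{symbols} and \ref{energy} develop the tools. We view $F$ as the fundamental group of a punctured sphere. The main point is that the degree of an isotropic subvariety, measured by the energy of harmonic maps, is a subharmonic function of the complex structure. In Section \ref{negative} this gives two negative results, which exclude certain invariant fibrations and certain invariant measures.

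In Section \ref{generic} we pass to the generic point $\rho$ of $X$. The first negative result bounds the tangent space of $X$ from above, and the Nielsen moves bound it from below. In Section \ref{count} the two bounds turn out to coincide. In Section \ref{adjacent} we deduce that the images of all non-cyclic proper free factors have the same reductive part. The case $n=3$, where two such factors may share only a cyclic group, is the delicate one. In Section \ref{unitary} the second negative result removes the unipotent radicals.

Our positive results are Theorems \ref{gelander} and \ref{wiegold}, in the last section. They say that, for all $n\ge3$:

\smallskip
$\bullet$ a Zariski dense $n$-tuple in a complex simple algebraic group is Nielsen equivalent to one whose first two entries generate a Zariski dense subgroup;

\smallskip
$\bullet$ for every $r$ there is $p_0(r)$ such that a finite simple group of Lie type, of rank at most $r$ and characteristic $p\ge p_0(r)$, has a single Nielsen class of generating $n$-tuples.

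\smallskip
Wiegold's conjecture was proved by Gilman \cite{Gi} for $\PSL_2(p)$, by Evans \cite{Ev} for $\PSL_2(2^m)$ and the Suzuki groups, and by Garion \cite{Ga} for $\PSL_2(q)$ when $n\ge4$. Avni and Garion \cite{AG} proved it for all groups of Lie type of rank $r$ when $n$ exceeds a function of $r$. We borrow from them the use of the Larsen--Pink theorem. The first statement above is Conjecture 4.2 of Gelander \cite{Ge}. Cohen and Vigdorovich \cite{CV} proved it for $\SL_2$ and for $n$ large with respect to the rank; the latter case is also treated by Cantat, Dupont and Martin-Baillon \cite{CDM}.

Three other sources of ideas should be named. Theorem \ref{fibration} is a non-linear version of a theorem of Boggi, Putman and Salter \cite{BPS}, by which pairs of pants generate the homology of a finite cover. Lemma \ref{variation} refines computations of Hitchin \cite{Hi} and Toledo \cite{To}. The lift of the Goldman form to $K_2$ appears in the work of Fock and Goncharov \cite{FG}.

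We do not obtain an explicit value of $p_0(r)$, and our method says nothing about small characteristic or the alternating groups. No computer calculation is needed.

\section{Symbols and the Goldman form}\label{symbols}

Let $\Omega$ be an algebraically closed field of characteristic $0$, and let $N\ge3$. A Steinberg symbol $\beta$ on $\Omega$, with values in a $\Q$-vector space, defines a central extension of $\SL_N(\Omega)$ \cite[\S12]{Mi}. The upper unitriangular group has a standard lift. So does the group of diagonal matrices with entries in any subgroup of $\Omega^*$ on which $\beta$ vanishes. The commutator of lifts of ${\rm diag}(s_i)$ and ${\rm diag}(t_i)$ is $\pm\sum\beta(s_i,t_i)$.

Put $R=\{x:\beta(x,\cdot)=0\}$, and let $B_R$ be the group of upper triangular matrices with diagonal entries in $R$. It has a standard lift, which is normalized by all upper triangular matrices. If a signed permutation matrix conjugates an element of $B_R$ into $B_R$, it respects its standard lift. By the Bruhat decomposition the same is true of any conjugating matrix. So every matrix with eigenvalues in $R$ has a \emph{canonical lift}, compatible with powers and with conjugation.

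Let $S$ be a compact oriented surface, and $\rho:\pi_1(S)\to\SL_N(\Omega)$ a representation whose boundary eigenvalues lie in $R$. We lift the standard generators, taking canonical lifts on the boundary, and call $W_\beta(S,\rho)$ the value of the defining relator. This is the value of the pulled back extension on the relative fundamental class. Thus it is additive in $\beta$, additive under cutting along a separating curve with eigenvalues in $R$, and multiplied by the degree in a finite cover.

\begin{lemma}\label{form}
{\rm(i)} $W_\beta(S,\rho)$ depends only on the semisimplification of $\rho$.

{\rm(ii)} Let $D,D'$ be derivations of $\Omega$ which kill the boundary eigenvalues, and let
$\beta(x,x')=(Dx\,D'x'-D'x\,Dx')/xx'$. Then, up to a universal non-zero factor, $W_\beta(S,\rho)$ is the Goldman form $\omega(D,D')$. This is the cup product, in parabolic cohomology and for the trace form, of the cocycles $D\rho\,\rho^{-1}$ and $D'\rho\,\rho^{-1}$.
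\end{lemma}

\begin{proof}
(i) The unipotent radical of a parabolic subgroup $P$ lifts to a normal subgroup of the preimage of $P$. The quotient is the preimage of a Levi subgroup. The quotient map respects canonical lifts, as one sees by triangularizing inside $P$.

(ii) The antisymmetrization in $D,D'$ of $(g,h)\mapsto\tr(g^{-1}Dg\,D'h\,h^{-1})$ is a $2$-cocycle. Computing commutators of diagonal matrices, we see that the symbol of its extension is a non-zero multiple of $\beta$. The cocycle vanishes on matrices killed by $D$ and $D'$. Each boundary element is conjugate to such a matrix, and its canonical lift is the conjugate of the trivial lift. Evaluating the relator gives the usual formula for the parabolic cup product \cite{GHJW}.
\end{proof}

\section{The energy of an isotropic subvariety}\label{energy}

We write $\Ch(\cdot)$ for the variety of $\SL_N(\C)$-characters of a group or of a surface. Let $S$ be a closed surface of genus at least $2$. Given a complex structure on $S$ and an irreducible representation, let $E$ be the least energy of an equivariant map from the universal cover to $\SL_N(\C)/\SU(N)$. It is attained by a unique harmonic map \cite{Co}, and it is smooth in both variables by the implicit function theorem. We normalize $dd^c$ so that $dd^cf=\Delta f\,dx\wedge dy$ on $\C$. Let $t=t_1+it_2$ be the parameter of a holomorphic family of complex structures, and put $\partial_j=\partial/\partial t_j$.

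\begin{lemma}\label{variation}
On the irreducible locus of $\Ch(S)$, the form $dd^cE$ is K\"ahler, and $|\grad E|^2\le2E$. If $Z$ is a subvariety on which $\omega$ vanishes, then, for the gradient along $Z$,
\[|\grad\partial_1E|^2+|\grad\partial_2E|^2\le\Delta_tE\le CE,\]
where $C$ depends, locally in $t$, only on the family.
\end{lemma}

\begin{proof}
Let $\nabla$ be the flat connection and $\psi$ its hermitian part for the harmonic metric, so that $E=\frac12\|\psi\|^2$. The tangent space is the space $\mathcal H$ of forms $\eta$ with $\nabla\eta=\nabla^*\eta=0$. The antilinear isometry $I\eta=*\eta^\dagger$ preserves $\mathcal H$ and exchanges the images of $\nabla$ and $\nabla^*$. Moreover $(\eta,I\eta')=\pm\omega(\eta,\eta')$ for the $L^2$ product.

We obtain $E$ by minimizing $\frac12\|\psi\|^2$ over the gauge transformations $e^s$, with $s$ hermitian. The Hessian in $s$ is $\|\nabla s\|^2$. The mixed derivative in $s$ and $\eta$ is ${\rm Re}(\eta,\nabla s)$, which vanishes for $\eta\in\mathcal H$. Hence $dE(\eta)={\rm Re}(\psi,\eta)$, and the Laplacian of $E$ along a holomorphic curve with tangent $\eta$ is $\|\eta\|^2$. This proves the first assertion.

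The Beltrami differential acts on real $1$-forms as a symmetric traceless operator $m$. Put $\theta_1=m\psi$ and $\theta_2=\pm I\theta_1$. With the metric held fixed, $\frac12\|\psi\|^2$ has derivatives $(\theta_j,\psi)$ and Laplacian $4\|\theta_1\|^2$ in $t$. Its mixed derivative in $t_j$ and $s$ is $2{\rm Re}(\theta_j,\nabla s)$. Since $m$ is symmetric, $\nabla^*\theta_j$ is hermitian, and $\nabla^*\nabla$ preserves hermitian sections. So minimizing over $s$ subtracts four times the squared norm of the projection of $\theta_j$ to the image of $\nabla$. For $j=2$ this is the norm of the projection of $\theta_1$ to the image of $\nabla^*$. Therefore
\[\Delta_tE=4\|P\theta_1\|^2\le CE,\]
where $P$ is the projection to $\mathcal H$. The gradients of $\partial_1E$ and $\partial_2E$ in $\mathcal H$ are $2P\theta_1$ and $\pm2IP\theta_1$. As $Z$ is isotropic, $TZ$ and $I(TZ)$ are orthogonal. The remaining inequality follows.
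\end{proof}

We shall use the following comparison principle. If $\varphi,\varphi'$ are smooth plurisubharmonic exhaustions of an affine variety of dimension $d$, and $\varphi-\varphi'$ is bounded above, then $\int(dd^c\varphi)^d\le\int(dd^c\varphi')^d$. It follows from Stokes' theorem applied to $\max(\varphi+C,(1+\varepsilon)\varphi')$; see \cite{De} for this calculus on singular varieties.

\begin{proposition}\label{degree}
Let $Z\subset\Ch(S)$ be a closed irreducible isotropic subvariety of dimension $d\ge1$, consisting of irreducible characters. Suppose that $\varphi=\sqrt{1+E}$ lies between two positive multiples of $\log(2+|x|)$ on $Z$, where $x$ denotes affine coordinates. Then $V(t)=\int_Z(dd^c\varphi)^d$ is finite, continuous and subharmonic.
\end{proposition}

\begin{proof}
Put $u=1+E$ and $\vartheta=1-|\grad E|^2/2u\in(0,1]$. Then $\varphi$ is plurisubharmonic. Up to a constant factor, $V=\int u^{-d/2}\vartheta$, the integral being taken for the K\"ahler volume of $Z$. A $K$-quasiconformal change of structure changes $E$ by a factor at most $K$. So $V$ is finite and continuous, by comparison.

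For $s>d/2$ put $J_s=\int u^{-s}$. Since $\Delta_ZE=d$, the divergence of $u^{-s}\grad E$ is $u^{-s}(d-2s+2s\vartheta)$. Its outward flux through the level sets of $E$ is non-negative, so $J_s$ is finite. The flux then tends to $0$ along a sequence of levels. Hence
\begin{equation}\label{limit}
(2s-d)J_s=2s\int u^{-s}\vartheta\longrightarrow dV\qquad(s\to d/2),
\end{equation}
and the convergence is locally bounded in $t$.

Let $\chi$ be a convex function on $[0,\infty)$ with compact support. Put $f=\partial_jE$, and let $p+iq$ be the hermitian product of $\grad E$ and $\grad f$. Differentiating $\chi(E)(dd^cE)^d/d!$ twice in $t_j$ gives the volume form times
\[\chi''f^2+\chi'\partial_j^2E+2\chi'f\Delta_Zf+\chi\Delta_Z\partial_j^2E,\]
plus, if $d\ge2$, the form $\chi\,(dd^cf)^2\wedge(dd^cE)^{d-2}/(d-2)!$. After two integrations by parts this form contributes
\[-(d-1)\chi'|\grad f|^2-\chi''\bigl(|\grad E|^2|\grad f|^2-p^2-q^2\bigr).\]
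Integrating the other terms by parts as well, we find
\begin{multline*}
\partial_j^2\int\chi(E)=\int\bigl(\partial_j^2E-|\grad f|^2\bigr)\bigl((d+1)\chi'+\chi''|\grad E|^2\bigr)\\
+\int\chi''\bigl((f-p)^2+q^2\bigr).
\end{multline*}
We discard the last integral and sum over $j$. By Lemma \ref{variation} the sum of the first factors lies in $[0,CE]$. Now let $\chi$ tend to $u^{-s}$, by cutting off its second derivative. The second factor tends to
\[su^{-s-1}\bigl(2(s+1)(1-\vartheta)-d-1\bigr)\ge-2s(s+1)u^{-s-1}\vartheta .\]
By dominated convergence $\Delta_tJ_s\ge-C'V$ as distributions, with $C'$ bounded as $s\to d/2$. Multiplying by $2s-d$ and using \eqref{limit}, we get $\Delta_tV\ge0$.
\end{proof}

\section{Negative results}\label{negative}

Let $n\ge3$, and let $\Sigma$ be a sphere with $n+1$ punctures. A simple closed curve $a$ surrounding exactly two punctures gives a \emph{splitting} $\pi_1(\Sigma)=A*_{\langle a\rangle}B$, where $B$ has rank $2$ and $A$ has rank $n-1$.

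Fix $p_1,\dots,p_{n-1}\in\C$ and $p_n=\infty$, and let the remaining puncture $p_0=\lambda$ move in $Y=\mathbb P^1\setminus\{p_1,\dots,p_n\}$. The group $\pi_1(Y)$ acts on $\Ch(\Sigma)$ by mapping classes. Let $\Pi$ be a subgroup of finite index, and $Y'$ the corresponding cover. At each cusp of $Y'$ the curve $a$ of some splitting is pinched. Near the cusp the surface consists of two thick parts of bounded geometry, of the ends at the punctures, and of a cylinder around $a$ whose length $\kappa$ tends to infinity.

For large $M$, remove the discs of radius $e^{-M}$ around the punctures, in the coordinates $z-p_i$ and $1/z$. To each boundary circle glue a \emph{cap}, namely a fixed Riemann surface of genus $2$ with a coordinate disc removed. We get a holomorphic family of closed surfaces $S_{\lambda,M}$, marked when $\lambda$ is lifted to the universal cover of $Y$. Nearby members are quasiconformally equivalent, uniformly in $M$. So $\log E$ and $\log V$ are locally Lipschitz in $\lambda$, uniformly in $M$ and in the representation or subvariety.

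\begin{lemma}\label{displace}
Let $x$ be the point of the character variety defined by $g_1,\dots,g_m\in\SL_N(\C)$. If the $g_i$ move a point $o$ of the symmetric space by at most $\delta$, then they move some point within distance $C(1+\delta)$ of $o$ by at most $C\log(2+|x|)$. Here $C$ depends only on $m$ and $N$.
\end{lemma}

\begin{proof}
The closure of the conjugacy class of the tuple contains a vector of minimal norm. On the set of such vectors the map to $x$ is proper, by the Kempf--Ness theorem. By the \L ojasiewicz inequality, some conjugate of the tuple has norm less than $C(1+|x|)^C$. The infimum of the norms of the conjugating matrices is a locally bounded semialgebraic function of the tuple, so it grows at most polynomially. Now take logarithms.
\end{proof}

\begin{theorem}\label{fibration}
Let $\bar X\subset\Ch(\Sigma)$ be an irreducible $\Pi$-invariant subvariety containing an irreducible character. Let $Z$ be a very general fibre of a $\Pi$-equivariant rational map on $\bar X$ with irreducible fibres. Suppose that the eigenvalues of every simple closed curve are constant on $Z$, and that $\omega$ vanishes on $Z$. Then, for the splitting at any cusp, the general fibre of $Z\to\Ch(A)\times\Ch(B)$ cannot have positive dimension.
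\end{theorem}

\begin{proof}
Suppose that it does, for a certain cusp. Then the same holds for all $\Pi$-translates of $Z$, as they are very general fibres too.

Every element of $\SL_N(\C)$ is a commutator. So on each cap we can fix an irreducible representation whose boundary class matches the generic one on $Z$. Let $\hat Z$ be the closure of the set of characters of the closed surface obtained by gluing these to general points of $Z$, in all possible ways. It is irreducible, since centralizers in ${\rm GL}_N$ are connected. All its points are irreducible on the caps, and it is isotropic by the additivity of $\omega$. Put $d=\dim Z$ and $d+e=\dim\hat Z$. The varieties $\hat Z$ obtained from the translates of $Z$ belong to one algebraic family, so their degrees are bounded.

Let $L$, $L_\Sigma$, $L_{AB}$ be the functions $\log(1+|x|^2)$, where $x$ runs over generating trace coordinates of the closed surface, of $\Sigma$, and of $A$ and $B$. We claim that on $\hat Z$, for large $M$,
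\begin{align}
\varphi&\ge C_\lambda^{-1}(L_\Sigma+M^{-1/2}L)-C',\label{lower}\\
\varphi&\le C(L_{AB}+\kappa^{-1/2}L_\Sigma+M^{-1/2}L)+C'.\label{upper}
\end{align}
The second inequality refers to $\lambda$ in a fixed sector at an arbitrary cusp, and to the splitting at that cusp. The constant $C_\lambda$ depends only on $\lambda$, and $C$ is independent of $\lambda$, $M$ and the translate. The constant $C'$ may depend on all three.

For \eqref{lower} use the length--area inequality: the square of a translation length is at most a constant times $E$ times the extremal length. A fixed curve has extremal length $O(1)$ if it lies in $\Sigma$, and $O(M)$ in general.

For \eqref{upper} we build an equivariant map, omitting additive constants. By Lemma \ref{displace} there are points $o_A,o_B$, moved $O(L_{AB})$ by the generators of $A$ and $B$, at distance $O(L_\Sigma)$ from each other. Each cap has a point of bounded displacement at distance $O(L)$ from these. Each boundary loop of a thick part has constant eigenvalues. So it has a point of bounded displacement within $O(L_{AB})$ of $o_A$ or $o_B$. Geodesic coning gives maps on the thick parts, of energy $O(L_{AB}^2)$, which send each boundary circle to the short segment at the chosen point. On the cylinders we interpolate geodesically. Displacement is convex, so this costs $O(L_\Sigma^2/\kappa)$ around $a$ and $O(L^2/M)$ near the caps. This proves the claim.

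By Proposition \ref{degree}, the degree $V_M(\lambda)$ of $\hat Z$ is subharmonic. We compare it with the mixed masses
\[\int_{\hat Z}(dd^cL_{AB})^i(dd^cL_\Sigma)^j(dd^cL)^l,\qquad i+j+l=d+e.\]
These are non-negative, and bounded in terms of $\deg\hat Z$. They vanish if $i+j>d$, and the one with $j=d$, $l=e$ is positive. At our special cusp they also vanish if $i=d$. Hence
\[v_Z(\lambda)=\limsup_{M\to\infty}M^{e/2}V_M(\lambda)\]
is positive. It is $O(1)$ at every cusp and $O(\kappa^{-1/2})$ at the special one, uniformly over the translates of $Z$. By the uniform Lipschitz bounds, the supremum of $v_Z$ over all translates is a continuous subharmonic function on $Y'$. It is bounded, hence constant. But it is positive and tends to $0$ at a cusp, a contradiction.
\end{proof}

\begin{theorem}\label{measure}
Let $\nu$ be a $\Pi$-invariant probability measure on the irreducible characters of $\Sigma$, with $\int L_\Sigma^2\,d\nu<\infty$. Suppose that, for almost every $\rho$ and every splitting, all eigenvalues of $\rho(A)$ and $\rho(B)$ have modulus $1$. Then $\nu$ gives no mass to the non-unitary characters.
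\end{theorem}

\begin{proof}
Let $g$ have eigenvalues of modulus $1$ and move a point $o$ by at most $\delta$, with $\delta$ bounded. Triangularize $g$ in a frame which is orthonormal at $o$, and rescale the $i$-th vector by $(1+\delta t)^{-i}$. This gives a path $o_t$, $t\ge0$, whose speed and displacement are $O(\delta/(1+\delta t))$. Thus we have a $g$-equivariant map on a half-cylinder, of energy $O(\delta)$, which we call a model end. In particular the infimum $e_\rho(\lambda)$ of the energies of $\rho$-equivariant maps on the punctured sphere is finite.

We show that $e_\rho$ is subharmonic. Fix model ends at the punctures. In the frame at $o_M$ each boundary element is within $o(1)$ of $\SU(N)$. The product of two commutators maps the irreducible points of $\SU(N)^4$ onto $\SU(N)$, and it is a submersion there. So $\rho$ extends over the caps, which can be attached at $o_M$ with energy $o(1)$. The energy $E_M(\lambda)$ of the extended representation is subharmonic, by Lemma \ref{variation}.

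The harmonic maps subconverge on compact subsets of $\Sigma$, because $\rho$ is irreducible. Hence $\liminf E_M\ge e_\rho$. Conversely, a map of finite energy can be interpolated geodesically with the model ends between the times $M/2$ and $M$. The cost tends to $0$, since the distance between the two maps has square integrable gradient, and so its square integral over this range is $o(M^2)$. Thus $E_M\to e_\rho$. The convergence is locally uniform by the Lipschitz bounds, and so $e_\rho$ is subharmonic.

Near a cusp, suppose that the generators of $A$ and $B$ move points $o_A$ and $o_B$ by at most $\delta$. Use model ends at the punctures and on the two outer thirds of the cylinder around $a$, and a geodesic on the middle third. We get
\[e_\rho(\lambda)\le C\bigl(\delta+(\mathrm{dist}(o_A,o_B)+\log\kappa)^2/\kappa\bigr).\]
By Lemma \ref{displace} this is $O(1+L_\Sigma^2)$, uniformly in $\lambda$ and $\rho$. The semisimplifications of $\rho|_A$ and $\rho|_B$ are unitary, so $\delta$ can be taken arbitrarily small. Hence $e_\rho\to0$ at the cusp. By dominated convergence, the subharmonic function $\int e_\rho\,d\nu$ on $Y'$ tends to $0$ at all cusps, and so it vanishes. An irreducible representation with $e_\rho=0$ is unitary.
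\end{proof}

\section{The generic point and its moves}\label{generic}

Until the end of Section \ref{unitary} we fix $n\ge3$, a subgroup $\Gamma$ of finite index in $\Aut(F)$, and an irreducible closed subvariety $X$ of $\Hom(F,\SL_N(\C))$. We assume that $X$ is invariant under $\Gamma$ and under conjugation, and contains an irreducible representation. It is defined over a countable algebraically closed field $k_0\subset\C$. Let $\Omega$ be an algebraic closure of the field generated over $k_0$ by the trace functions on $X$. Let $\rho:F\to\SL_N(\Omega)$ have the generic character.

Put $\g=\mathfrak{sl}_N(\Omega)$, with the trace form $\ip{\ }{\ }$. We write $w\xi$ for $\Ad\rho(w)\xi$, and superscripts denote fixed points. The map $D\mapsto D\rho\,\rho^{-1}$ identifies the space $T$ of $k_0$-derivations of $\Omega$ with a subspace of $H^1(F,\g)$. This is the tangent space of $X$ at $\rho$, modulo conjugation.

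For a free factor $A$, let $L_A$ be the Zariski closure of $\rho(A)$, let $H_A$ be its identity component, and let $\h_A$ be its Lie algebra. The radical of the trace form on $\h_A$ is the Lie algebra $\un_A$ of the unipotent radical. We set
\[\m_A=\h_A/\un_A=\m_A'\oplus\z_A,\qquad\delta(A)=\dim\m_A,\]
with $\m_A'$ semisimple and $\z_A$ central. For $w\in F$, let $\tor_w$ be the Lie algebra of the maximal torus in the closure of $\langle\rho(w)\rangle$. A vector in the Lie algebra of a torus is \emph{rational} if it is a $\Q$-combination of cocharacters. The trace form is positive definite on rational vectors.

The matrix $\rho(w)$ is conjugate to $tg_0$, where $g_0$ is defined over $k_0$ and $t$ is a point of a $k_0$-torus commuting with $g_0$. Hence, for $u\in T$,
\begin{equation}\label{uw}
u(w)\in u_w+(1-w)\g\quad\text{for a unique }u_w\in\tor_w.
\end{equation}
The vector $u_w$ records the logarithmic derivatives of the eigenvalues of $\rho(w)$.

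The semisimplification $\bar\rho_A$ of $\rho|_A$ has reductive closure $\bar L_A$, which we may assume defined over $k_0$. Differentiating $\bar\rho_A$ gives a map
\[r_A:T\to H^1(A,\m_A),\qquad r_A(u)(w)\in u_w+(1-w)\m_A .\]
The $\bar L_A$-character variety of $A$ is finite over $\Ch(A)$ \cite{Vi}. It follows that $r_A(u)=0$ if and only if $u_w=0$ for all $w\in A$. It also follows, since $\rho$ is generic, that $r_A$ can be computed along any curve of $X$ through $\rho$ on which the image of $A$ stays in $L_A$.

Let $\X_A$ be the space of $A$-invariant linear forms on $\m_A$. It is spanned by the differentials of the characters of $L_A$. For $\chi\in\X_A$ the function $w\mapsto\chi(u_w)$ is additive on $A$. Any $A$-invariant form on $\h_A$ agrees on semisimple elements with a member of $\X_A$, as one sees by restricting it to a Levi subalgebra.

Let $F=A*\langle c\rangle$. For $w$ in a subgroup of finite index of $A$, the automorphisms $c\mapsto wc$ and $c\mapsto cw$ which fix $A$ belong to $\Gamma$. So we stay in $X$ if we multiply $\rho(c)$, on either side, by an element of $H_A$. Thus for $\xi\in\h_A$ the \emph{moves} $\lf_c(\xi)$ and $\rt_c(\xi)$ belong to $T$. These are the cocycles which vanish on $A$ and send $c$ to $\xi$ and to $c\xi$, respectively. Since $\g^F=0$,
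\begin{equation}\label{kernel}
\lf_c(\xi)=0\text{ in }T\iff\xi=\mu-c\mu\text{ for a unique }\mu\in\g^A.
\end{equation}
These pairs $(\xi,\mu)$ form the Lie algebra of an algebraic subgroup of $H_A\times C_{\SL_N}(\rho(A))$. In particular $\mu$ is nilpotent, or rational, when $\xi$ is.

Let $a$ be primitive in $A$, and put $B=\langle a,c\rangle$. We can identify $F$ with $\pi_1(\Sigma)$ so that $(A,B,a)$ is a splitting. The loops around the punctures are $c^{-1}$, $ca$, and a basis of $A$ with product $a^{-1}$. Let $T^\partial$ consist of the $u\in T$ such that $u_w=0$ for these loops. Let $\mathcal F$ consist of those with $u_w=0$ for all simple closed curves $w$. Put $\mathcal N=\ker r_A\cap\ker r_B$.

Powers of Dehn twists preserve $X$. Taking Zariski closures, the twist deformation along a simple closed curve $w$ by any $\zeta\in\tor_w$ lies in $T^\partial$. Its $\omega$-product with $u\in T^\partial$ is $\pm\ip\zeta{u_w}$ \cite{Go}. For $w=a$ this deformation is $\tw(\zeta)=\lf_c(\zeta)-\rt_c(\zeta)\in\mathcal N$.

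\begin{proposition}\label{twists}
We have $\mathcal N\cap\mathcal F=0$ and $\mathcal N=\tw(\tor_a)$. Moreover $\tw(\zeta)=0$ if and only if $\ip\zeta{u_a}=0$ for all $u\in T^\partial$.
\end{proposition}

\begin{proof}
Cutting along $a$ and using Lemma \ref{form}, we see that $\omega(\mathcal N,u)=0$ whenever $u\in T^\partial$ and $u_a=0$. So $\mathcal N\cap\mathcal F$ lies in the kernel of $\omega|_{\mathcal F}$. This kernel is a foliation on the image $\bar X$ of $X$ in $\Ch(F)$, because $\omega$ is closed. The maximal algebraic subvarieties tangent to a foliation, through very general points, are the fibres of a rational map \cite[\S2.3]{LPT}. Here this map is equivariant under the mapping classes coming from $\Gamma$, and its fibres satisfy the hypotheses of Theorem \ref{fibration}. They contain the leaves of $\mathcal N\cap\mathcal F$, which are algebraic. Hence $\mathcal N\cap\mathcal F=0$.

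An element of $\mathcal N$ orthogonal to $T^\partial$ is orthogonal to all twists. So it lies in $\mathcal F$, and is zero. Thus $\mathcal N$ embeds in the dual of $\{u_a:u\in T^\partial\}$, and $\tw(\tor_a)$ maps onto this dual.
\end{proof}

\section{A dimension count}\label{count}

We keep the notation $A,B,a,c$. Let $\mathfrak s$ be the Lie algebra of a Levi subgroup of $H_A$, and put $\mathfrak l=\mathfrak s\cap\ker\lf_c$. For $\lambda=\mu-c\mu\in\mathfrak l$, as in \eqref{kernel}, the form $\chi_\lambda=\ip\mu\cdot$ on $\h_A$ belongs to $\X_A$.

\begin{lemma}\label{torus}
{\rm(i)} The restriction $\X_B\to\tor_a^*$ is injective.

{\rm(ii)} $\mathfrak l$ is the Lie algebra of a torus.

{\rm(iii)} The map $\lambda\mapsto\chi_\lambda$ from $\mathfrak l$ to $\tor_a^*/\X_B$ is injective.
\end{lemma}

\begin{proof}
The maps in (i) and (iii) are defined over $\Q$, so it suffices to consider rational vectors.

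(i) Let $\chi$ vanish on $\tor_a$. For $\xi\in\tor_c$, the move $u=\lf_a(\xi)$ keeps the image of $B$ in $L_B$. So $\chi(\xi)=\chi(u_a)=0$. The corresponding character has finite order on $a$ and on $c$, whence $\chi=0$.

(ii) Let $\lambda=\mu-c\mu\in\mathfrak l$ be nilpotent. Then $\mu-\lambda$ is conjugate to $\mu$. A torus of the Levi subgroup scales $\lambda$ and fixes $\mu$, so the whole line $\mu+\Omega\lambda$ consists of conjugates of $\mu$. Hence $\lambda\in[\g,\mu]$, which is orthogonal to $\mathfrak s$. Thus $\lambda=0$.

(iii) Let $\lambda\ne0$ be rational. As $\mu$ and $\mu-\lambda$ are conjugate, $2\ip\mu\lambda=\ip\lambda\lambda>0$. Call a primitive element $b$ of $A$ \emph{good} if $\chi_\lambda$ agrees on $\tor_b$ with a member of $\X_{\langle b,c\rangle}$. Assume, for a contradiction, that $a$ is good, and let $\chi\in\X_B$ be the corresponding form.

Write $A=\langle a\rangle*A_1$ and $A'=A_1*\langle c\rangle$. For $\xi\in\h_{A'}$ put $u=\lf_a(\xi)$ and $u'=\rt_a(c\xi)$. Then $u(ca)\equiv u'(ca)$ modulo $(1-ca)\g$, while $u(c)=u'(c)=0$. Therefore
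\[\ip\mu\xi=\chi(u_a)=\chi(u_{ca})=\chi(u'_{ca})=\chi(u'_a)=\ip\mu{c\xi}.\]
So $\ip\mu\cdot$ is $A'$-invariant on $\h_{A'}$. It follows that $\lambda\perp\h_{A'}$, and that the primitive elements of $A_1$ are good.

By Nielsen's theorem every primitive element $b$ of $A$ is then good, and $\lambda\perp\tor_b$. The $\tor_b$ span a submodule of $\m_A$ on which no non-zero member of $\X_A$ vanishes. By complete reducibility this submodule contains $\m_A^A$, and so it contains the vector representing $\chi_\lambda$. Hence $\ip\mu\lambda=0$, a contradiction.
\end{proof}

\begin{proposition}\label{equal}
All proper free factors of rank at least $2$ have the same $\delta$. Moreover:

{\rm(i)} $\ker r_A=\lf_c(\mathfrak s)=\rt_c(\mathfrak s)$, and $r_B$ maps this space onto the kernel of $H^1(B,\m_B)\to H^1(\langle a\rangle,\m_B)$;

{\rm(ii)} $\m_A^a=\m_B^a=\tor_a$;

{\rm(iii)} in $\tor_a^*$, the space $\X_A+\X_B$ is spanned by $\X_B$ and the $\chi_\lambda$;

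{\rm(iv)} $r_A$ and $r_B$ are surjective.
\end{proposition}

\begin{proof}
The kernel of $H^1(B,\m_B)\to H^1(\langle a\rangle,\m_B)$ has dimension $\delta(B)+\dim\X_B-\dim\m_B^a$, and it contains $r_B(\ker r_A)$. On each side of $\Sigma$, the curve $a^{\pm1}$ is a product of loops around punctures. So $\X_A+\X_B$ annihilates $u_a$ for all $u\in T^\partial$. By Proposition \ref{twists} and Lemma \ref{torus},
\[\dim\mathcal N\le\dim\tor_a-\dim(\X_A+\X_B)|_{\tor_a}\le\dim\tor_a-\dim\X_B-\dim\mathfrak l .\]
Together with $\lf_c(\mathfrak s)\subseteq\ker r_A$ this gives
\begin{equation}\label{chain}
\delta(A)-\dim\mathfrak l\le\dim\ker r_A\le\delta(B)-(\dim\m_B^a-\dim\tor_a)-\dim\mathfrak l .
\end{equation}
Thus $\delta(A)\le\delta(B)$.

Call two factors $A=A_1*\langle b\rangle$ and $A'=A_1*\langle c\rangle$ \emph{adjacent} if $F=A_1*\langle b\rangle*\langle c\rangle$. Taking $a\in A_1$, we get $\delta(A)\le\delta(B)\le\delta(A')$. By symmetry these are equalities. Any two factors of rank $n-1$ are joined by a chain of adjacent ones, so $\delta$ is constant. In particular an inclusion between proper free factors of rank at least $2$ induces an isomorphism between their algebras $\m$.

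Now all the inequalities above are equalities. This gives (i)--(iii); for right moves replace $c$ by $c^{-1}$. By (i), the image of $r_B$ contains the cocycles vanishing on $a$, and by symmetry those vanishing on $c$. So $r_B$ is onto. This also settles $r_A$ when $n=3$. When $n>3$, the moves on each generator of $A$, by the algebra $\h$ of the other generators of $A$, already span $H^1(A,\m_A)$.
\end{proof}

For $A$ proper of rank at least $2$, the trace form defines an $A$-equivariant projection $p_A:\un_A^\perp\to\m_A$.

\begin{lemma}\label{orth}
{\rm(i)} The moves vanish on $\un_A$, and $\lf_c$ is injective on $\m_A'$.

{\rm(ii)} If $A$ and $A'$ are adjacent, then $\un_{A'}$ is orthogonal to $\h_A$ and to $\g^A$.

{\rm(iii)} If $u\in T$ is represented by a cocycle with $u(A)\subseteq\un_A^\perp$, then $r_A(u)$ is the class of $p_A\circ u$. The same holds for $B$.

{\rm(iv)} If $u\in T$ is represented by a cocycle with $u(A)\perp\h_A$ and $u(B)\perp\h_B$, then $u=0$.
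\end{lemma}

\begin{proof}
(i) By Proposition \ref{equal}(i), the left and right $H_A$-orbits of the character of $\rho$ are both open in the same component of the fibre over $\Ch(A)$. The two actions commute, so the left stabilizer is constant on a dense subset of the left orbit. Hence it is normal. Modulo its identity component, $H_A$ is the image of a Levi subgroup, so the stabilizer contains the unipotent radical. Its image in $\m_A$ is a toral ideal, and so it is central.

(ii) By (i), each $\xi\in\un_{A'}$ is $\mu-b\mu$ with $\mu\in\g^{A'}$ nilpotent. In particular $\xi\perp\g^A$. By \eqref{uw}, applied to $\lf_c$, we have $\h_A\subseteq\tor_c+(1-c)\g$. As $\mu$ is nilpotent and commutes with $\rho(c)$, it is orthogonal to this space. Hence $\ip\xi\eta=\ip\mu{\eta-b^{-1}\eta}=0$ for $\eta\in\h_A$.

(iii) The value of $p_A\circ u-r_A(u)$ at each $w\in A$ is orthogonal to $\tor_w$. By surjectivity this class is $r_A(u')$ for some $u'\in T$. Then $u'_w=0$ for all $w\in A$, so $r_A(u')=0$.

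(iv) By (iii) and Proposition \ref{twists}, the cocycle is $\tw(\zeta)$ plus the coboundary of some $\mu$. On $A$ it is the coboundary of $\mu$, and on $B$ that of $\mu+\zeta$. So $\ip\mu\cdot$ is invariant on $\h_A$, and $\ip{\mu+\zeta}\cdot$ is invariant on $\h_B$. Thus $\ip\zeta\cdot\in\X_A+\X_B$ on $\tor_a$, and $\tw(\zeta)=0$.
\end{proof}

\section{Adjacent free factors}\label{adjacent}

Let $A=A_1*\langle b\rangle$ and $A'=A_1*\langle c\rangle$ be adjacent. By Lemma \ref{orth}(ii), the projection $p_{A'}$ induces an $A_1$-equivariant map $\pi=\pi_{A'A}:\m_A\to\m_{A'}$, whose adjoint is $\pi_{AA'}$.

\begin{proposition}\label{isometry}
The map $\pi$ is a bijective isometry. It sends $\m'_A$ to $\m'_{A'}$ and $\z_A$ to $\z_{A'}$, and it is rational on $\z_A$. The map $\theta=\pi^{-1}c\,\pi$ induces a Lie automorphism of $\m'_A$, and $\rt_c(\xi)=\lf_c(\theta\xi)$ for all $\xi\in\m_A$.
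\end{proposition}

\begin{proof}
Choose a primitive $a\in A_1$, put $B=\langle a,c\rangle$, and identify $\m_B$ with $\m_{A'}$. Note that $\pi$ is the identity on $\tor_a$.

\smallskip
{\bf Step 1.} \emph{$\pi$ is bijective.} If $\pi\xi=0$, then $\lf_c(\xi)=0$ by Lemma \ref{orth}(iv). So $\xi$ is represented by some $\lambda=\mu-c\mu\in\mathfrak l$ orthogonal to $\h_B$. Then $\ip\mu\cdot$ is $B$-invariant on $\h_B$, and $\lambda=0$ by Lemma \ref{torus}(iii). Thus $\theta$ is defined, and Lemma \ref{orth}(iv) gives $\rt_c(\xi)=\lf_c(\theta\xi)$. We let $B$ act on $\m_A$ through $\pi$.

\smallskip
{\bf Step 2.} \emph{$\theta$ is orthogonal.} Consider the triples $(\xi,\eta,\mu)\in\h_A\times\h_A\times\g^A$ with
\[c(\xi+\mu)=\eta+\mu.\]
They form the Lie algebra of an algebraic group, and every $\xi$ occurs, by Step 1. We denote $p_A$ by a bar. Both $p_B\mu$ and $\bar\mu$ are fixed by $a$ and pair with $\tor_a$ as $\mu$ does. So $p_B\mu=\pi\bar\mu$, by Proposition \ref{equal}(ii), and
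\[\theta(\bar\xi+\bar\mu)=\bar\eta+\bar\mu.\]
Put $\mathfrak c=\m_A^A\cap\m_B^B\subseteq\tor_a$. By Proposition \ref{equal}(iii), the space $\m_A^A$ is spanned by $\mathfrak c$ and the $\bar\mu$ of the triples with $\xi=0$. Hence $\m_A$ is spanned by $\mathfrak c$ and the vectors $\bar\xi+\bar\mu$.

Since $\xi+\mu$ and $\eta+\mu$ have the same norm, so have $\bar\xi+\bar\mu$ and $\bar\eta+\bar\mu$. Also $\theta$ fixes $\mathfrak c$ and preserves products with $\mathfrak c$. So $\theta$ is orthogonal. Commutators of triples have $\bar\mu=0$, so $\theta$ induces a Lie automorphism of $\m_A'$. It therefore preserves $\z_A$. It is rational there, as one sees by taking triples which are cocharacters.

We record a consequence, using Lemma \ref{orth}(i) to adjust by elements of $\un_A$. Given $\xi\in\m_A$ and a lift $\eta\in\h_A$ of $(1-\theta)\xi$, there is $y\in\h_A+\g^A$ with
\begin{equation}\label{primitive}
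(1-c)y=\eta,\qquad\bar y\in\xi+\mathfrak c,\qquad p_By=\pi\bar y .
\end{equation}
The same holds with $ca$ in place of $c$.

\smallskip
{\bf Step 3.} \emph{$\pi$ is an isometry.} The $\xi$ such that $\ip\xi{\xi'}=\ip{\pi\xi}{\pi\xi'}$ for all $\xi'$ form a $B$-submodule $\mathfrak e$, which contains $\tor_a=\m_A^a$. If $\theta\xi=\xi$, take $y\in\g^c$ as in \eqref{primitive}. For $u=\lf_c(\xi')$ we have
\[\ip{\bar y}{\xi'}=\ip y{u_c}=\ip{\pi\bar y}{u_c}=\ip{\pi\bar y}{\pi\xi'}.\]
So $\xi\in\mathfrak e$. Likewise the fixed vectors of $ca$ lie in $\mathfrak e$.

It remains to consider the sum $\m_0$ of the irreducible $B$-submodules in which none of $a$, $c$, $ca$ has a non-zero fixed vector. It is orthogonal to the other isotypic components for both forms. For $\xi,\xi'\in\m_0$, the moves $u=\lf_c(\xi)$ and $u'=\lf_c(\xi')$ lie in $T^\partial$, by \eqref{primitive}. They vanish on $A$, so their cup product consists only of the two boundary terms at $c$ and $ca$. By \eqref{primitive} it is $\pm\ip{Q\xi}{\xi'}$, where
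\[Q=(1-c)^{-1}-(1-ca)^{-1}=(1-c)^{-1}c(1-a)(1-ca)^{-1}\]
acts on $\m_0$. By Lemma \ref{form}(i) we may also compute it from $r_B(u)$ and $r_B(u')$. This gives $\pm\ip{\pi Q\xi}{\pi\xi'}$, with the same sign. As $Q$ is invertible, $\m_0\subseteq\mathfrak e$.

\smallskip
{\bf Step 4.} \emph{$\pi$ respects the centres.} The space $\pi\z_A$ is a $B$-submodule of $\m_B$ on which $a$ has finite order. If it were not central, it would contain a non-zero $a$-invariant semisimple ideal. This ideal meets $\m_B^a=\tor_a$ non-trivially, so $a$ has infinite order on it. Hence $\pi\z_A\subseteq\z_{A'}$. By symmetry equality holds, and then $\pi\m_A'=\m_{A'}'$.

\smallskip
{\bf Step 5.} \emph{$\pi$ is rational on $\z_A$.} Embed $\Omega$ in $\C$, and replace $\rho(c)$ by $t\rho(c)$, with $t$ near $1$ in the central torus of a Levi subgroup of $H_A$. For very general $t$ we again have a generic point of $X$. The map $\theta|_{\z_A}$ is rational and varies continuously, so it is constant.

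The logarithms of the characters of $H_B$, evaluated on elements of $B$, define a holomorphic function $f$ of $\log t\in\z_A$. It takes values in $\z_B/(1-c)\tor$, where $\tor=\z_B^a=\z_A^a$. By Lemma \ref{orth}(iii), its differential is induced by the map $\pi$ at the point $t$. So $f$ induces a local isometry
\[\z_A/(1-\theta)\tor\longrightarrow\z_B/(1-c)\tor\]
of non-degenerate complex Euclidean spaces. Such a map is affine. The characters are algebraic functions of $t$, so the linear part of $f$ is rational. Finally $\pi(1-\theta)\zeta=(1-c)\zeta$ for $\zeta\in\tor$. Thus $\pi$ is rational on $(1-\theta)\tor$ and on its orthogonal complement.
\end{proof}

On $\m_A'$ the map $\theta$ is determined by the relation $\rt_c(\xi)=\lf_c(\theta\xi)$. So it does not depend on $A'$, and it becomes $w\theta w'$ when $c$ is replaced by $wcw'$, with $w,w'\in A$. Letting $c$ act by $\theta$, we get an action of $F$ on $\m_A'$ which depends only on $A$. Since $\pi^{-1}=\pi_{AA'}$, the map $\pi$ intertwines the actions for $A$ and $A'$. We thus have, up to isomorphism, a single representation
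\[\sigma:F\to\Aut(\m'),\]
whose restriction to each proper free factor $A$ of rank at least $2$ is the action on $\m_A'$.

A left move on $c$ multiplies $\sigma(c)$ by an arbitrary inner automorphism and fixes $\sigma|_A$. Hence the character of $\sigma$ is generic in a component $\mathcal M$ of $\Hom(F,\Aut(\m'))$. Let $k\subseteq\Omega$ be the algebraic closure of the field generated by its traces.

Let $\U_A\subset\Omega^*\otimes\Q$ be spanned by the values $\chi(\rho(w))$, where $\chi$ is a character of $H_A$, $w\in A$ and $\rho(w)\in H_A$. We call these the \emph{units} of $A$. The space $\U_A$ is a quotient of $H_1(A,\Hom(H_A,\Omega^*)\otimes\Q)$. The logarithmic derivative of a unit along $u$ is the pairing of its cycle with $r_A(u)$. As $r_A$ is onto, $\U_A$ contains no non-zero constant.

If $w\in A$ is primitive, $\U_w$ denotes the span of the units coming from powers of $w$. By Proposition \ref{isometry}, the space $\U_a$ is the same for $A$ and for $B$. Up to roots, each eigenvalue of $\rho(w)$, for $w\in A$, is the product of a unit coming from a power of $w$ and a monomial in the eigenvalues of $\sigma(w)$.

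\begin{proposition}\label{lattice}
Fix a basis of $F$. Let $T'$ be the $\Omega$-span of the moves on its members by vectors of the algebras $\m'$. Let $T_\Q$ be the $\Q$-span of the moves by rational vectors of the algebras $\z$. These spaces do not depend on the basis, and $T=T'+\Omega T_\Q$. The logarithmic derivative of any unit is zero along $T'$ and rational along $T_\Q$. Moreover $T_\Q$ kills $k$.
\end{proposition}

\begin{proof}
Left and right moves give the same spaces, by Proposition \ref{isometry}. So permutations and inversions do not matter. Replace $c$ by $bc$. Only the moves on $b$ change. Put $A''=A_1*\langle bc\rangle$, which is adjacent to both $A$ and $A'$. The new right move by $\xi\in\h_{A''}$ is the cocycle $u$ with $u(A_1)=0$, $u(b)=b\xi$, $u(c)=-\xi$. Choose $\eta\in\h_{A'}$ and $\eta'\in\h_A$ with
\[\pi_{AA'}\eta=b\,\pi_{AA''}\xi,\qquad\pi_{A'A}\eta'=-\pi_{A'A''}\xi .\]
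By Lemma \ref{orth}(iv), $u=\lf_b(\eta)+\lf_c(\eta')$. The maps $\pi$ preserve the semisimple parts and the rational central vectors. This proves the independence.

Now take a basis containing a basis of $A$. By Lemma \ref{orth}(iii), $r_A(\lf_b\eta)$ is the cocycle with $A_1\mapsto0$ and $b\mapsto\pi_{AA'}\eta$, and similarly for the other generators of $A$. These classes span $H^1(A,\m_A)$, and $\ker r_A$ consists of moves. This gives the assertions on $T$ and on the units. Central moves do not change $\sigma$.
\end{proof}

\section{Conditions under which $\rho$ is unitary}\label{unitary}

Fix an identification $F=\pi_1(\Sigma)$. Let $\U$ be the sum of the spaces $\U_A+\U_B$ over all splittings of $\Sigma$. By Proposition \ref{lattice}, $\U$ has finite dimension modulo constants. Let $z_1,\dots,z_m\in\Omega^*$ represent elements of $\U$ forming a basis modulo constants. They are algebraically independent over $k$, since their logarithmic derivatives are independent rational forms on $T_\Q$.

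A derivation killing $k$ and $\U$ lies in $\ker r_A\cap\ker r_B$ for every splitting. Every simple closed curve lies on one side of some splitting, so this derivation is zero by Proposition \ref{twists}. Thus $\Omega$ is algebraic over $k(z_1,\dots,z_m)$, and its $k$-derivations form the space $\Omega T_\Q$.

We want to make all the units of modulus $1$ at once. The obstruction would be a multiplicative relation among them with a constant of the wrong size.

\begin{lemma}\label{constants}
Every constant in $\U$ has modulus $1$.
\end{lemma}

\begin{proof}
Embed $k$ in $\C$, over $k_0$, so that $\sigma$ becomes unitary. This is possible because the unitary points are Zariski dense in $\mathcal M$ and $k_0$ is countable. Embed $\Omega$ in the field of Hahn series over $k$ with value group $\Q^m$, sending the $z_i$ to the basic monomials. Taking leading terms gives a homomorphism from $\Omega^*$ to $\U^+=\U+k^*\otimes\Q$, which induces the identity on $\U^+$. We use it to view linear forms on $\U^+$ as functions on $\Omega^*$.

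Let $\mathfrak b$ be the sum of the $\U_w$ over the loops $w$ around the punctures. Let $\V$ consist of the linear maps $\U^+\to\R$ which vanish on $\mathfrak b$ and on $k^*$. Let $\mathcal A$ consist of those which vanish on $\mathfrak b$ and equal $\log|\cdot|$ on $k^*$. For a splitting $(A,B,a)$, let $\V_1\subseteq\V$ be the annihilator of $\U_a$. Let $\V_0\subseteq\V$ and $\mathcal A_0\subseteq\mathcal A$ be the annihilators of $\U_A+\U_B$.

The set $\mathcal A_0$ is not empty. Indeed, suppose that the product of a unit of $A$ and a unit of $B$ is constant. By Proposition \ref{equal}(i) the second unit lies in $\U_a\subseteq\U_A$, and so the product is trivial. It will suffice to find $\ell_0\in\mathcal A$ which lies in $\mathcal A_0$ for every splitting.

For $v\in\V$ and $\ell\in\V\cup\mathcal A$, the formula
\[\beta(x,x')=v(x)\ell(x')-\ell(x)v(x')\]
defines a Steinberg symbol. In fact, if $x\neq0,1$, then either the leading terms of $x$ and $1-x$ both lie in $k^*$, or one of them is $1$, or they are opposite. Both $v$ and $\ell$ vanish on the eigenvalues at the punctures. So $W(v,\ell)=W_\beta(\Sigma,\rho)$ is defined. It is linear in $v$ and additive in $\ell$.

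\smallskip
{\bf Claim 1.} \emph{$W$ is non-degenerate on $\V$, and $\V_1^\perp=\V_0$.}

A rational $v\in\V$ defines a $k$-derivation $D_v\in T^\partial$ with $D_vz_i=v(z_i)z_i$. For every $x\in\Omega^*$, the series $D_vx/x$ is integral, with residue $v(x)$. By Lemma \ref{form}(ii), $W(v,v')$ is a fixed non-zero multiple of the residue of $\omega(D_v,D_{v'})$.

By Propositions \ref{equal} and \ref{lattice}, $r_A\oplus r_B$ identifies $\V_1/\V_0$ with the sum of the parabolic cohomology spaces of the two sides of $\Sigma$, with coefficients in $\z$. On this space $\omega$ is the sum of the two cup products, by Lemma \ref{form}. These are rational and non-degenerate. The space $\V_0$ consists of the twists $\tw(\zeta)=\lf_c((1-\theta)\zeta)$, with $\zeta\in\z_A^a$. It is orthogonal to $\V_1$, and by Proposition \ref{twists} it is in perfect rational duality with $\V/\V_1$. The same statements therefore hold for the residues, and the claim follows.

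\smallskip
{\bf Claim 2.} \emph{$W(v,\ell)=0$ for $v\in\V_1$ and $\ell\in\mathcal A_0$.}

Now $v$ and $\ell$ also vanish on the eigenvalues of $a$. So we may cut along $a$, semisimplify each side, and pass to a finite cover. On a subgroup of finite index of $A$, we can write $\bar\rho_A$ as a product $ts$ of two commuting homomorphisms. Here $t$ takes values in the central torus of $\bar L_A^\circ$, made diagonal, and its entries are units of $A$. After conjugation, $s$ takes values in the $k$-points of the derived group of $\bar L_A^\circ$.

The symbol $\beta$ vanishes on the units of $A$, because $\ell$ does. It vanishes on $k^*$, because $v$ does. So $t$ and $s$ have standard lifts, which are homomorphisms. These commute, as the derived group is perfect. On a boundary element their product is the canonical lift: to see this, triangularize $s$ over $k$ by an element of the derived group of the centralizer of the torus. So the relator has trivial value. The same argument applies to $B$.

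\smallskip
By Claim 1 there is a unique $\ell_0\in\mathcal A$ with $W(\V,\ell_0)=0$. For any splitting and any $\ell\in\mathcal A_0$, Claim 2 gives $\ell-\ell_0\in\V_1^\perp=\V_0$. Hence $\ell_0\in\mathcal A_0$.
\end{proof}

\begin{theorem}\label{normal}
The Lie algebras $\h_A$, for $A$ a proper free factor of rank at least $2$, all coincide. In particular they are normalized by $\rho(F)$. If they are zero, then $X$ has only one character.
\end{theorem}

\begin{proof}
Fix a maximal compact subgroup of $\Aut(\m')(\C)$. The points of $\mathcal M$ with values in it form a product $\mathcal M_c$ of cosets of a compact connected group. The stabilizer of $\mathcal M$ in $\Aut(F)$ preserves Haar measure on $\mathcal M_c$. Almost every point of $\mathcal M_c\times(S^1)^m$ defines an embedding into $\C$ of the field generated over $k_0$ by the traces of $\sigma$ and the $z_i$. Extending uniformly over each finite extension, we get a probability measure on the $k_0$-embeddings $\iota:\Omega\to\C$.

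By Lemma \ref{constants}, $|\iota z|=1$ almost surely for all $z\in\U$. For the same reason the measure does not depend on the $z_i$: two choices are related by isogenies and translations of compact tori. A mapping class coming from $\Gamma$ induces an automorphism of $\Omega$ which preserves $k$ and $\U$. Thus the law $\nu$ of the character of $\iota\rho$ is invariant under a subgroup of finite index of the mapping class group.

The traces of $\rho$ are algebraic functions on $\mathcal M_c\times(S^1)^m$, and the logarithm of a non-zero real analytic function on a compact connected manifold is square integrable. So $\int L_\Sigma^2\,d\nu<\infty$. For each splitting, the eigenvalues of $\iota\rho(A)$ and $\iota\rho(B)$ have modulus $1$. By Theorem \ref{measure}, $\iota\rho$ is unitary for some $\iota$.

Consequently every $\h_A$ is the complexification of a subalgebra of one compact form of $\g$, and $\un_A=0$. For adjacent factors, $\pi$ is the orthogonal projection between two subspaces of a definite space. It is a bijective isometry, so $\h_A=\h_{A'}$. Smaller factors of rank at least $2$ have the same dimension, and hence the same algebra. If this algebra is zero, then $T=0$ by Proposition \ref{lattice}.
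\end{proof}

\section{Positive results}\label{results}

Let $\mathbf G$ be a simple algebraic group. In characteristic $0$ the pairs generating a Zariski dense subgroup form an open subset $\mathcal O$ of $\mathbf G^2$, defined over $\Q$ (see \cite{BGGT} and \cite[Lemma 4.4]{Ge}).

We also need the following case of a theorem of Deng and Yamanoi \cite[Theorem A(i)]{DY}. Consider a complex representation, with reductive Zariski closure, of the fundamental group of a smooth projective surface, and a connected curve $C$ on the surface. If the normalization of each component of $C$ has finite monodromy, then so has $C$.

\begin{theorem}\label{gelander}
Let $\mathbf G$ be a simple algebraic group over $\C$, and let $n\ge3$. Every $n$-tuple which generates a Zariski dense subgroup of $\mathbf G$ is Nielsen equivalent to one whose first two entries generate a Zariski dense subgroup.
\end{theorem}

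\begin{proof}
We may assume that $\mathbf G$ is adjoint, and embed it in $\SL_N$ by the adjoint representation. Let $X_0$ be a component, through the given tuple, of the Zariski closure of its Nielsen class. Its stabilizer $\Gamma$ has finite index in $\Aut(F)$. The generic point of $X_0$ generates an infinite group which is irreducible on the Lie algebra. So this group is Zariski dense in $\mathbf G$.

Apply Theorem \ref{normal} to the closure $X$ of the set of $\SL_N$-conjugates of $X_0$. The common algebra $\h_A$ is an ideal of the Lie algebra of $\mathbf G$. If it is not zero, the generic point of $X_0$ lies in the open set $\mathcal O\times\mathbf G^{n-2}$. Then so does some point of the Nielsen class, as required.

Suppose that it is zero. Then the character of the given representation $\rho$ is fixed by $\Gamma$, and $\rho(A)$ is finite for every proper free factor $A$. By Selberg's lemma there is a characteristic subgroup $K$ of finite index in $F$ with $\rho(K)$ torsion-free. Thus $\rho(K\cap A)=1$ for all such $A$. In particular $\rho|_K$ factors through the fundamental group of the compactification of the cover of $\Sigma$ defined by $K$.

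Over a finite cover of $Y$ these compact curves form an algebraic family, whose monodromy fixes the class of $\rho|_K$. After a further cover we complete it to a semistable family, with smooth projective total space. As $\rho|_K$ is irreducible, it extends to a projective representation of the fundamental group of the union of the fibres over $Y$. A small loop around a component of a fibre over a cusp acts by Dehn twists along vanishing cycles. These cycles have trivial image, so the image of the loop centralizes $\rho(K)$, and is trivial. Hence the representation extends to the whole surface. Its closure is a finite extension of $\mathbf G$.

Each component of a fibre over a cusp is rational, or is a compactified cover of one side of a splitting. So its normalization has trivial monodromy. But the monodromy of the whole fibre contains the infinite group $\rho(K)$. This contradicts the theorem of Deng and Yamanoi.
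\end{proof}

\begin{theorem}\label{wiegold}
For every $r$ there is $p_0(r)$ with the following property. Let $G$ be a finite simple group of Lie type, of rank at most $r$ and characteristic $p\ge p_0(r)$. Then, for every $n\ge3$, any two generating $n$-tuples of $G$ are Nielsen equivalent.
\end{theorem}

\begin{proof}
By \cite{AG} the statement holds when $n$ exceeds a function of $r$. So we may fix $n$ and the root system. Let $\mathbf G$ be the adjoint group over $\overline\F_p$, so that $G$ is the derived group of the fixed group of a Frobenius map. We take $p$ large throughout, and extend $\mathcal O$ to an open subscheme over some ring $\mathbb Z[1/N_0]$. We use two facts.

(a) Let $\Phi$ be a Frobenius map defining an $\F_q$-form of $\mathbf G$. A proper subvariety of bounded degree contains a fraction $O(1/q)$ of the elements of $(\mathbf G^\Phi)'$. Indeed it has $O(q^{\dim\mathbf G-1})$ rational points.

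(b) By Larsen and Pink \cite[Theorems 0.5 and 0.6]{LP}, there is a constructible family of proper algebraic subgroups with the following property. Every finite subgroup of $\mathbf G$ not contained in one of them lies between $(\mathbf G^\Phi)'$ and $\mathbf G^\Phi$, for some Frobenius map $\Phi$. In characteristic $0$ no pair of $\mathcal O$ lies in a member of the family. By constructibility the same holds for large $p$.

We first show that every generating $n$-tuple of $G$ is equivalent to one with $(x_1,x_2)\in\mathcal O$. Otherwise take counterexamples with $p\to\infty$. Their ultraproduct is a tuple over a field isomorphic to $\C$. It is Zariski dense, since by (a) the groups $G$ do not lie in proper algebraic subgroups of bounded degree. The Nielsen transformation given by Theorem \ref{gelander} then works for almost all the counterexamples, a contradiction.

For such a tuple, (b) gives $(\mathbf G^\Phi)'\le H\le\mathbf G^\Phi$, where $H=\langle x_1,x_2\rangle$ and $\Phi$ defines an $\F_q$-form. Choose the tuple, within its Nielsen class, so that $q$ is maximal. We claim that $H=G$. If all the entries are fixed by $\Phi$, this holds because $G$ is perfect. So suppose that $\Phi(x_3)\ne x_3$, and consider $f(h)=\tr\Ad(hx_3)$ for $h\in(\mathbf G^\Phi)'$. We have
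\[f(h)^q-f(h)=\tr\bigl(\Ad h\,(\Ad\Phi(x_3)-\Ad x_3)\bigr).\]
The adjoint representation is irreducible. So the right side is a non-zero polynomial in $h$, and $f$ is a non-constant one. By (a), $f(h)\in\F_q$ for a fraction $O(1/q)$ of the $h$, and $f$ takes any given value on a fraction $O(1/q)$. The subfields of $\overline\F_p$ of order less than $q$ have at most $2q/p$ elements in all. Also $(x_1,hx_3)\notin\mathcal O$ for a fraction $O(1/q)$, since $(x_1,x_2)\in\mathcal O$.

Hence, for large $p$, there is $h\in H$ such that $(x_1,hx_3)\in\mathcal O$ and $f(h)$ lies in no field of order at most $q$. The tuple $(x_1,hx_3,x_2,\dots)$ is in the same Nielsen class, and its field is larger. This contradiction proves the claim.

Thus every generating tuple is equivalent to one of the form $(x_1,x_2,1,\dots,1)$. Finite simple groups have spread at least $2$ \cite{BGK}. In a group of spread at least $2$, all generating $n$-tuples of this form are Nielsen equivalent when $n\ge3$, by a lemma of Evans \cite{Ev} (see also \cite{Lu}).
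\end{proof}

\begin{corollary}
There is $p_0$ with the following property. Let $G$ be a $4$-dimensional finite simple linear, symplectic or unitary group of characteristic $p\ge p_0$, and let $(x,y)$ be the image in $G$ of one of the generating pairs of \cite{PTV}. Then, for all $n\ge3$, every generating $n$-tuple of $G$ is Nielsen equivalent to $(x,y,1,\dots,1)$.
\end{corollary}

\end{document}
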